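# Multiplicative matchings in all finite groups of bounded exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blasiak, Church, Cohn, Grochow, Naslund, Sawin and Umans proved a power saving for tricolored sum-free sets in abelian groups of bounded exponent. They deduced that these groups cannot prove $\omega=2$ in the Cohn–Umans framework. We remove the hypothesis "abelian" from both conclusions. We also prove an exponential saving in symmetric groups, and rule out symmetric and alternating groups as a route to $\omega=2$. There are two new ingredients. First, a slice rank bound for any subgroup, normal or not, bounds matchings in the whole group. Second, a finite $p$-group of bounded exponent has an abelian section of polynomial size. This settles the bounded exponent case of a question of Pyber.

## 1. Introduction

A *multiplicative matching* in a finite group $G$ is a family of triples $(x_i,y_i,z_i)$ such that $x_iy_jz_k=1$ if and only if $i=j=k$. For abelian $G$ this is a tricolored sum-free set. Let $M(G)$ be the largest size of a matching, and put
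$$\widetilde M(G)=\sup_k M(G^k)^{1/k}\ \ge\ M(G).$$

Nonempty sets $A_i,B_i,C_i\subseteq G$ form an *STPP construction* if the equation
$$(ab^{-1})(b'c^{-1})(c'a'^{-1})=1\qquad(a\in A_i,\ b\in B_i,\ b'\in B_j,\ c\in C_j,\ c'\in C_k,\ a'\in A_k)$$
forces $i=j=k$, $a=a'$, $b=b'$ and $c=c'$. The group-theoretic approach [5, 6] bounds the matrix multiplication exponent $\omega$ using the fact that
$$\sum_i(|A_i||B_i||C_i|)^{w/3}\le\sum_{\chi\in\operatorname{Irr}G}\chi(1)^w \tag{1}$$
holds at $w=\omega$. If (1) holds throughout $[2,w_0]$, the construction proves no bound better than $w_0$.

### Previous results

Building on [7, 9], the paper [1] proved $M(G)\le3|G|^{1-\varepsilon_\ell}$ for **abelian** groups of exponent at most $\ell$ (Theorem A). It deduced that these groups cannot give $\omega=2$ (Theorem B). For a prime power $q$ it proved $M((\mathbb Z/q)^r)\le3(qJ(q))^r$, where
$$J(q)=\frac1q\inf_{0<x<1}\frac{1+x+\dots+x^{q-1}}{x^{(q-1)/3}}\le J(2)=e^{-0.05663\ldots}.$$
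This base is optimal, by work of Kleinberg–Sawin–Speyer, Norin and Pebody (see [11]).

For nonabelian groups, the strongest results we know of are the following.

- Blasiak, Church, Cohn, Grochow and Umans [2], overlapping with Petrov [14], treated nilpotent groups of bounded exponent under an extra condition on the Jennings series. They showed that slice rank bounds pass from a **normal** subgroup to the whole group, and highlighted solvable groups as an open problem.
- In symmetric groups, [2] ruled out constructions from three Young subgroups. Arbitrary subsets were left open.
- Sawin [18] proved an exponential saving in the powers of a fixed finite group.
- Blasiak, Cohn, Grochow, Pratt and Umans [3] ruled out $\omega=2$ from a single triple of subsets in a group of Lie type.

### New results

**Theorem 1.** For every $\ell$ there is $\varepsilon_\ell\in(0,1)$ such that every finite group $G$ of exponent at most $\ell$ satisfies $\widetilde M(G)\le|G|^{1-\varepsilon_\ell}$.

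**Theorem 2.** Every STPP construction in a finite group of exponent at most $\ell$ satisfies (1) for $2\le w\le2/(1-\varepsilon_\ell)$. Hence no family of finite groups of bounded exponent proves $\omega=2$ through (1).

Behrend's construction [4] gives $M(\mathbb Z/N)=N^{1-o(1)}$. So Theorem 1 yields a characterization: a subgroup-closed class of finite groups has a uniform power saving if and only if its exponents are bounded.

**Theorem 3.**

(a) If $q$ is a prime power and $G$ has any subgroup isomorphic to $(\mathbb Z/q)^r$, then $\widetilde M(G)\le J(q)^r|G|$.

(b) $M(\operatorname{Sym}(n))=n!\,e^{-\Theta(n)}$.

(c) There is an absolute $\varepsilon_0>0$ such that every STPP construction in a direct product of symmetric and alternating groups of degrees at least $4$ satisfies (1) for $2\le w\le2+\varepsilon_0$. If all degrees are at least $10^4$, it satisfies (1) for every $w\ge2$, and so proves no bound at all.

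Theorem 1 rests on a result in group theory. Let $\operatorname{ab}(P)$ be the largest order of an abelian section (a quotient of a subgroup) of $P$. Pyber [15] asked whether $\operatorname{ab}(P)\ge|P|^c$ for all finite $p$-groups, with $c>0$ absolute. The question is listed as open in [8]. The known general bound is $|P|^{c/\log\log|P|}$; see [17].

**Theorem 4.** For every $\ell$ there is $c_\ell>0$ such that every finite $p$-group $P$ of exponent at most $\ell$ satisfies $\operatorname{ab}(P)\ge|P|^{c_\ell}$.

The proof of Theorem 4 uses an ultraproduct and Zelmanov's solution of the restricted Burnside problem. It gives no explicit value for $c_\ell$ or $\varepsilon_\ell$. Theorem 3 does not depend on it. We do not improve the known constants for abelian groups.

Section 2 proves Theorem 3 and reduces Theorems 1 and 2 to Theorem 4. Sections 3–7 prove Theorem 4.

We write $x^y=y^{-1}xy$, $[x,y]=x^{-1}x^y$ and $x^K=\{x^k:k\in K\}$.

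## 2. Matchings and subgroups

Let $D_K$ be the indicator function of $xyz=1$ on $K^3$. Let $\operatorname{sr}(K)$ be its slice rank over a chosen field. We use three facts from [1].

- A diagonal tensor with $N$ nonzero entries has slice rank $N$ (Tao's lemma, Lemma 4.7). Restriction does not increase slice rank.
- Tensoring with an $s\times s\times s$ tensor multiplies slice rank by at most $s$ (Proposition 4.2).
- If $q$ is a power of $p$, then $\operatorname{sr}((\mathbb Z/q)^r)\le3(qJ(q))^r$ over $\mathbb F_p$ (Propositions 4.13 and 4.15).

**Lemma 2.1.** For every subgroup $K\le G$ and every field, $M(G)\le|G:K|\operatorname{sr}(K)$.

*Proof.* Let $R$ be a set of representatives for the cosets $Kg$. Put $m=|R|$ and
$$\Omega=\{(a,g,b)\in R\times G\times R:\ agb^{-1}\in K\}.$$
Define a tensor $T$ on $\Omega^3$ as follows. Its value at $\big((a,x,b),(b',y,c),(c',z,a')\big)$ is $1$ if $a=a'$, $b=b'$, $c=c'$ and $xyz=1$, and is $0$ otherwise.

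The bijection $(a,g,b)\mapsto(agb^{-1},(a,b))$ identifies $T$ with the tensor product of $D_K$ and a tensor of side $m^2$. So $T$ has slice rank at most $m^2\operatorname{sr}(K)$.

Take a matching $(x_i,y_i,z_i)$ of size $N$ in $G$. For $a\in R$ and $i\le N$, let $b,c\in R$ represent $Kax_i$ and $Kax_iy_i$, and put
$$X_{a,i}=(a,x_i,b),\qquad Y_{a,i}=(b,y_i,c),\qquad Z_{a,i}=(c,z_i,a).$$
These lie in $\Omega$, and $T(X_{a,i},Y_{a,i},Z_{a,i})=1$.

Conversely, suppose $T(X_{a,i},Y_{a',j},Z_{a'',k})=1$. Then $x_iy_jz_k=1$, so $i=j=k$. Also $a''=a$, and $Kax_i=Ka'x_i$ gives $a'=a$. Thus $T$ restricts to a diagonal of size $mN$, and $mN\le m^2\operatorname{sr}(K)$. ∎

The next lemma is a quantitative form of the reduction in [1, 2]. It uses the construction of Ruzsa and Szemerédi [16].

**Lemma 2.2.** For every STPP construction in $G$ and every $w\ge2$, the left side of (1) is at most $\widetilde M(G)^{w/2}$.

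*Proof.* First suppose there are $t$ triples and all the sets have size $N$. Identify each set with $\mathbb Z/N$. By [4] there is $S\subseteq\mathbb Z/N$ of size $Ne^{-O(\sqrt{\log N})}$ in which $s+s'=2s''$ forces $s=s'=s''$.

For each index $i$, each $x\in\mathbb Z/N$ and each $s\in S$, take the elements $a\in A_i$, $b\in B_i$, $c\in C_i$ labelled $x$, $x+s$, $x+2s$. Form the triple $(ab^{-1},bc^{-1},ca^{-1})$.

Suppose entries with parameters $(x,s)$, $(x',s')$, $(x'',s'')$ multiply to $1$. The STPP gives equal indices and
$$x=x'',\qquad x+s=x'+s',\qquad x'+2s'=x''+2s''.$$
So $s+s'=2s''$, and all parameters agree. Therefore
$$M(G)\ge tN^2e^{-O(\sqrt{\log N})}.\tag{2}$$

In general put $v_i=|A_i||B_i||C_i|$. The STPP is preserved by direct products and by cyclically rotating $(A,B,C)$. In $G^{3k}$, take the product of $k$ copies of each of the three rotations.

Let $t_\mu$ be the number of index sequences of length $k$ in which each $i$ occurs $\mu_i$ times. Keep only the triples whose three index sequences all have type $\mu$. This leaves $t_\mu^3$ triples of sets, all of size $N_\mu=\prod v_i^{\mu_i}$.

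Now $\sum_\mu t_\mu N_\mu^{2/3}=(\sum v_i^{2/3})^k$, and there are polynomially many types. Applying (2) to the best type and letting $k\to\infty$ gives $\sum v_i^{2/3}\le\widetilde M(G)$. Finally, $\sum v_i^{w/3}\le(\sum v_i^{2/3})^{w/2}$. ∎

**Proof of Theorem 3.** (a) Lemma 2.1 gives $M(G^k)\le3(J(q)^r|G|)^k$. Since $M(G^{jk})\ge M(G^k)^j$, the factor $3$ can be removed.

(b) Both $\operatorname{Sym}(n)$ and $\operatorname{Alt}(n)$ contain $(\mathbb Z/2)^r$ with $r=\lfloor n/2\rfloor-1$. This gives the upper bound.

For the lower bound, let $m$ be maximal with $m(m+1)/2\le n$. The triangle construction of [6] gives one triple of subgroups of $\operatorname{Sym}(n)$ with the triple product property, each of order $N=\prod_{i\le m}i!$. Here $N^2=n!\,e^{-O(n)}$. Now apply (2).

(c) For a factor $F$ of degree $n$, put $b(F)=J(2)^r|F|<|F|$, with $r$ as in (b). By (a), the product has $\widetilde M\le\prod b(F)$. The right side of (1) is multiplicative over direct products. By Lemma 2.2, it therefore suffices to show that
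$$b(F)^{w/2}\le\sum_{\chi\in\operatorname{Irr}F}\chi(1)^w.$$
The group $F$ has at most $2e^{\pi\sqrt{2n/3}}$ conjugacy classes. For $n\ge10^4$ this is at most $J(2)^{-r}$. Then some $\chi$ has $\chi(1)^2\ge b(F)$, which proves the inequality for all $w\ge2$. For the finitely many other factors, $b(F)^{w/2}\le|F|\le\sum\chi(1)^w$ when $w\ge2$ is close enough to $2$. ∎

The following lemma is due to Thompson [19]. We include its short proof.

**Lemma 2.3.** A finite $p$-group $P$ has a subgroup of class at most $2$ and order at least $\operatorname{ab}(P)$.

*Proof.* Take $K\le P$ minimal with $|K:K'|\ge\operatorname{ab}(P)$, and suppose $[K',K]\ne1$. Factor out a normal subgroup of $K$ that has index $p$ in $[K',K]$. This preserves minimality, so we may assume $|[K',K]|=p$.

Put $C=C_K(K')<K$. The commutator pairing $K\times K'\to[K',K]$ shows that $|K:C|=|K':K'\cap Z(K)|$. The three subgroups lemma gives $C'\le K'\cap Z(K)$. Hence $|C:C'|\ge|K:K'|$, a contradiction. ∎

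**Proof of Theorems 1 and 2 from Theorem 4.** Assume $G\ne1$. At most $\log_2\ell$ primes divide $|G|$. Apply Theorem 4 and Lemma 2.3 to a largest Sylow subgroup. This gives a $p$-subgroup $K$ of class at most $2$ with $|K|\ge|G|^{c_\ell/\log_2\ell}$.

Let $r_j$ be the rank of the $j$th factor of the Jennings series of $K$. By [2, §3], over $\mathbb F_p$,
$$\operatorname{sr}(K)\le3|K|\exp\left(-\frac{(\sum jr_j)^2}{18\sum j^2r_j}\right).$$
By Lazard's formula, the $j$th term of the series is $\prod_{ip^k\ge j}\gamma_i(K)^{p^k}$. If $K$ has exponent $p^e$, this is trivial for $j>2p^{e-1}$. So $r_j=0$ for $j>\ell$, and
$$\frac{(\sum jr_j)^2}{\sum j^2r_j}\ge\frac{\sum jr_j}{\ell}\ge\frac{\log_p|K|}{\ell}.$$
Lemma 2.1 now gives $M(G)\le3|G|^{1-\varepsilon_\ell}$ for some $\varepsilon_\ell>0$. This bound also applies to all powers of $G$, which proves Theorem 1.

Theorem 2 follows from Lemma 2.2, because the right side of (1) is at least $|G|$. ∎

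## 3. Small conjugacy classes give abelian sections

The first lemma is in the spirit of P. M. Neumann's theorem on commuting probability.

**Lemma 3.1.** For every finite $p$-group $P$,
$$\log\operatorname{ab}(P)\ge\log|P|-2\,\mathbb E_{x\in P}\log|x^P|.$$

*Proof.* For normal subgroups $N\le H$ of $P$, define
$$\Delta(H/N)=\mathbb E_{x\in P}\log|H/N:C_{H/N}(x)|\ge0.$$
We show that a nonabelian $H/N$ can be replaced by a smaller section of this kind, lowering its log order by some $t>0$ and lowering $\Delta$ by at least $t/2$. Iterating from $P/1$ then proves the lemma.

Passing to $P/N$, assume $N=1$. Choose $z\in H\setminus Z(H)$ with $[z,P]\subseteq Z(H)$. Then $\theta(h)=[h,z]$ is a $P$-equivariant homomorphism $H\to Z(H)$. Its kernel $C$ and its image $L\ne1$ are normal in $P$. The sections $C$ and $H/L$ both have log order $\log|H|-t$, where $t=\log|L|$.

Put $I_x=\theta(C_H(x))$. Then
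$$\Delta(H)-\Delta(C)=t-\mathbb E_x\log|I_x|.$$

On the subgroup $\{h\in H:[h,x]\in L\}$, the map $h\mapsto[h,x]$ is a homomorphism with kernel $C_H(x)$. Call its image $L_x$. Then
$$\Delta(H)-\Delta(H/L)=\mathbb E_x\log|L_x|.$$

For $h\in C_H(x)$ we have $[h,xz]=\theta(h)$, so $I_x\subseteq L_{xz}$. Since $xz$ is uniform in $P$, the two decreases sum to at least $t$. One of them is therefore at least $t/2$. ∎

The next lemma passes from a subset to a subgroup. Its conditioning step was suggested by Lampert's argument for trilinear forms [13].

**Lemma 3.2.** Let $L$ be a nonempty subset of a finite $p$-group $P$, with $\log|x^P|\le b$ for all $x\in L$. For every integer $m\ge1$,
$$\log\operatorname{ab}(P)\ge\log|L|-mb-\frac4m\log|P|.$$

*Proof.* Choose $x$ uniformly in $L$. Then choose $y_1,\dots,y_m$ independently and uniformly in $C_P(x)$. Put $C_j=C_P(y_1,\dots,y_j)$, and fix $0\le j<m$ with
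$$\mathbb E\log|C_j:C_{j+1}|\le\frac{\log|P|}{m}.$$

The tuple $(y_1,\dots,y_j)$ has entropy at most $j\log|P|$. Given $x$, it has entropy at least $j(\log|P|-b)$. So its mutual information with $x$ is at most $jb$. Since $x\in C_j$, we get $\mathbb E\log|C_j|\ge\log|L|-jb$. Hence $S=C_j\cap C_P(x)$ satisfies $\mathbb E\log|S|\ge\log|L|-mb$.

Now condition on $x,y_1,\dots,y_j$, and put $f(y)=\log|y^{C_j}|$. Then $f(yy')\le f(y)+f(y')$. Each $y\in C_P(x)$ is the product of the two uniform elements $y_{j+1}$ and $y_{j+1}^{-1}y$ of $C_P(x)$. So for $y\in S$,
$$\log|y^S|\le f(y)\le2\,\mathbb E_{y_{j+1}}\log|C_j:C_{j+1}|.$$
Apply Lemma 3.1 to $S$ and take expectations. ∎

## 4. A limit of counterexamples

Suppose Theorem 4 is false. Then there are a prime $p$, a power $\ell$ of $p$, and nontrivial finite groups $G_i$ of exponent dividing $\ell$ such that
$$\log\operatorname{ab}(G_i)/\log|G_i|\to0.$$
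In particular $|G_i|\to\infty$. From now on, $G$ is a nonprincipal ultraproduct of the $G_i$.

By Zelmanov's theorem [21], a finite $d$-generator group of exponent dividing $\ell$ has order bounded in terms of $d$ and $\ell$. So the $d$-generator subgroups of $G$ are finite $p$-groups of bounded order. In particular, $G$ satisfies an Engel law $[g,x,\dots,x]=1$.

An *internal* set or map is an ultraproduct of finite sets or of maps between them. Cardinalities of internal sets are compared coordinatewise. For a nonempty internal set $X$, put
$$\delta(X)=\lim\frac{\log|X_i|}{\log|G_i|},$$
with the limit taken along the ultrafilter. This is the coarse dimension of Hrushovski [10]. Adapting terminology of Wagner [20], we call an arbitrary set **broad** if it contains an internal set with $\delta>0$. A *σ-internal* set is a countable union of internal sets.

We use three standard facts.

**Pigeonhole.** An internal map $f$ on $X$ has a fibre of dimension at least $\delta(X)-\delta(f(X))$. It is also injective on some internal subset with the same image.

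**Saturation.** A countable family of internal sets with the finite intersection property has nonempty intersection. So an internal set covered by countably many internal sets is covered by finitely many of them. Consequently, witnesses to a σ-internal relation can be chosen by an internal function on any internal set of points that have witnesses.

**Uniformity.** If $R\subseteq X\times Y$ is σ-internal, then $\{x:R_x\text{ is broad}\}$ is σ-internal. If also $X$ is nonempty and internal, and every fibre $R_x$ is broad, then $R$ contains an internal set of dimension greater than $\delta(X)$.

To check uniformity, write $R$ as an increasing union of internal sets $R_n$. By saturation, $R_x$ is broad exactly when $|(R_n)_x|\ge|G|^{1/n}$ for some $n$. For the second assertion, saturation gives one $n$ that works for all $x\in X$.

All modules below are over $\mathbb F_p$. Subgroups and modules need not be internal. A module is **almost faithful** if its kernel is not broad. A set *stabilizes a flag* if it preserves a finite chain of subspaces, running from $0$ to the whole module, and acts trivially on each factor. We write $\operatorname{Fix}_V(\Lambda)$ for the vectors fixed by $\Lambda$.

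**Lemma 4.1.** The following hold in every internal section of $G$, with the same normalization of $\delta$. Let $B$ be a broad subgroup.

(a) Every broad internal set $K$ contains an element $x$ with $x^K$ broad.

(b) If $N\trianglelefteq B$ and $B/N$ is solvable, then $N$ is broad.

(c) If a finite subgroup $\Lambda$ normalizes $B$, then $C_B(\Lambda)$ is broad.

(d) The set $\widetilde Z(B)=\{z\in B: z^K\text{ is not broad for any internal }K\subseteq B\}$ is a normal subgroup of $B$, and it is not broad.

(e) Let $V$ be an almost faithful $B$-module. No broad subset of $B$ stabilizes a flag in $V$. If $\Lambda\le B$ is finite, then $\operatorname{Fix}_V(\Lambda)$ is an almost faithful $N_B(\Lambda)$-module.

*Proof.* (a) Suppose not. Call an internal subgroup $C$ *large* if the set of cosets $\{Ck:k\in K\}$ has dimension $0$. Finite intersections of large subgroups are large. By assumption, the centralizer of each element of $K$ is large. Hence so is the centralizer of each element of $KK^{-1}$.

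Given $\eta>0$, choose a large $C$ whose dimension exceeds the infimum over large subgroups by less than $\eta$. Then $\delta(x^C)<\eta$ for every $x\in L=KK^{-1}\cap C$. Pigeonhole gives $\delta(L)\ge\delta(K)$. Applying Lemma 3.2 coordinatewise to $L\subseteq C$ yields
$$0\ge\delta(K)-m\eta-4/m.$$
This is false if we take $m$ large and then $\eta$ small.

(b) By (a), the derived subgroup of a broad group contains a broad set $x^{-1}x^K$. Iterate.

(c) First let $\Lambda=\langle x\rangle$. Take a broad internal $K_0\subseteq B$, and put $K_{j+1}=\{[g,x]:g\in K_j\}$. The Engel law gives $K_j=\{1\}$ eventually, so $\delta(K_{j+1})<\delta(K_j)$ for some $j$. The map $g\mapsto[g,x]$ then has a broad fibre $F\subseteq K_j$, and $FF^{-1}\subseteq C_B(x)$. For general $\Lambda$, induct along a subnormal series with cyclic factors.

(d) We have $(zz')^K\subseteq z^Kz'^K$ and $(z^g)^K=z^{gK}$, so $\widetilde Z(B)$ is a normal subgroup. By (a), it is not broad.

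(e) A group that stabilizes a flag has solvable image. So the first assertion follows from (b).

Suppose the kernel of $N_B(\Lambda)$ on $\operatorname{Fix}_V(\Lambda)$ is broad. Since $\operatorname{Aut}\Lambda$ is finite, pigeonhole shows that its intersection $N$ with $C_B(\Lambda)$ is broad. Let $I$ be the augmentation ideal of $\mathbb F_p[\Lambda]$, which is nilpotent. Put $V_j=\{v:I^jv=0\}$. For $g\in N$ and $v\in V_{j+1}$,
$$I^j(g-1)v=(g-1)I^jv=0.$$
So $N$ stabilizes the flag $(V_j)$, a contradiction. ∎

## 5. A minimal module

Let $\nu$ be the least positive integer such that some broad subgroup $H\le G$ has an almost faithful module annihilated by $(h-1)^\nu$ for all $h\in H$. The regular module of $G$ shows that $\nu\le\ell$. Clearly $\nu>1$.

**Lemma 5.1.** The integer $\nu$ is not a power of $p$.

*Proof.* Suppose $\nu=p^e$, and let $\bar H$ be the image of $H$ on such a module. Then $\bar H$ has exponent dividing $\nu$.

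Let $F\le\bar H$ be finite, and let $A$ be a maximal abelian normal subgroup of $F$. Then $C_F(A)=A$. For $x\in F$ and $a\in A$ we have $(ax)^\nu=x^\nu=1$. So $A/A^p$ is annihilated by
$$1+x+\dots+x^{\nu-1}=(x-1)^{\nu-1}.$$
The kernel of $F$ on $A/A^p$ acts trivially on each factor of the series $A\ge A^p\ge\dots\ge A^{p^e}=1$. This kernel therefore has derived length at most $e+1$.

Let $V'$ be the quotient of $\mathbb F_p[\bar H]$ by the two-sided ideal generated by all $(h-1)^{\nu-1}$. If finitely many elements $z$ act trivially on $V'$, then each $z-1$ already lies in the corresponding ideal of $\mathbb F_p[F]$, for some finite $F$. These elements then act trivially on the module $A/A^p$ for $F$. So the kernel of $\bar H$ on $V'$ has derived length at most $e+1$.

By Lemma 4.1(b), $V'$ is an almost faithful $H$-module. This contradicts the minimality of $\nu$. ∎

We may therefore write
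$$\nu=mq,\qquad q\text{ a power of }p\text{ (possibly }1),\qquad m\ge2,\qquad p\nmid m.$$
For a subset $B\subseteq G$, put
$$B^{[q]}=\{x^q:x\in B\},\qquad\Pi(B)=\{x^qy^q:x,y\in B\}.$$
For a subgroup $H$, let $V_H$ be the quotient of $\mathbb F_p[H]$ by the two-sided ideal generated by all $(h-1)^\nu$.

**Lemma 5.2.** There is a broad subgroup $H$, generated by an internal set, such that $V_H$ is almost faithful and $\delta$ attains a maximum on the internal subsets of $\Pi(H)$.

*Proof.* In a subgroup realizing $\nu$, take a broad internal set $K=K^{-1}$ containing $1$. Let $K^n$ be the set of products of $n$ elements of $K$. Let $Z_n$ be the set of $z\in K^n$ such that $z-1$ is a sum of at most $n$ terms $g(h-1)^\nu g'$ with $g,h,g'\in K^n$. Read coordinatewise, these definitions give internal sets for nonstandard integers $n$ too.

For finite $n$, the set $Z_n$ lies in the kernel of an almost faithful module, so $\delta(Z_n)=0$. Let $\alpha$ be the supremum of $\delta(\Pi(K^n))$ over finite $n$. The internal condition
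$$|Z_n|\le|G|^{1/n}\quad\text{and}\quad|\Pi(K^n)|\le|G|^{\alpha+1/n}$$
holds for every finite $n\ge1$. By overspill, it holds for some infinite $n$.

Put $K_1=K^{\lfloor\sqrt n\rfloor}$ and $H=\langle K_1\rangle\subseteq K^n$. The kernel of $V_H$ lies in $Z_n$, so it is not broad. Every internal subset of $\Pi(H)$ has dimension at most $\alpha$, and $\Pi(K_1)$ has dimension $\alpha$. ∎

Fix this $H$, put $V=V_H$, and fix an internal set $A\subseteq\Pi(H)$ of the maximal dimension $\alpha$.

Membership in $H$ is σ-internal. So is the condition that a fixed polynomial expression in elements of $H$ annihilates $V$, because this means it is a finite sum of terms $g(h-1)^\nu g'$. Finite conjunctions and projections of σ-internal conditions are σ-internal. This covers every relation to which we apply uniformity below.

For a finite tuple $\bar x$ in $H$, define the subgroup
$$D(\bar x)=\{y\in C_H(\bar x):\ (y-1)(x_i^q-1)V=0\text{ for all }i\}.$$

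**Lemma 5.3.** Let $B\le H$ be broad.

(a) The set $B^{[q]}$ is broad.

(b) If $B\le C_H(\bar x)$, then $B\cap D(\bar x)$ is broad. In particular, $D(\bar x)$ is always broad.

*Proof.* (a) Suppose $B^{[q]}\subseteq\widetilde Z(B)$. Then the regular module of $B/\widetilde Z(B)$ is almost faithful for $B$ and is annihilated by all $(h-1)^q$. This contradicts $q<\nu$. So some $q$th power has a broad set of $B$-conjugates.

(b) By iteration it suffices to treat a single element $x$. Put $U=x^q-1$, so that $U^m=0$ on $V$. Let $B_j$ be the kernel of $B$ on $U^jV$. Then $B_m=B$. We show that if $j\ge2$ and $B_j$ is broad, then $B_{j-1}$ is broad.

Take $y\in B_j$ and put $Y=y^q-1$. Then $YU^j=0$ and $Y^m=0$. Since $x$ and $y$ commute, we have on $V$
$$0=(xy-1)^{mq}U^{j-2}=(Y+y^qU)^mU^{j-2}=m\,y^qY^{m-1}U^{j-1}.$$
Indeed, every other binomial term contains $Y^m$, $YU^j$ or $U^m$.

As $p\nmid m$, the module $U^{j-1}V$ is annihilated by $(y-1)^{(m-1)q}$ for all $y\in B_j$. By minimality of $\nu$, the kernel of $B_j$ on this module is broad. This proves the step, so $B_1$ is broad.

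The last assertion follows from Lemma 4.1(c). ∎

For each $u\in A$, choose internally a pair $(x_1,x_2)$ in $H$ with $u=x_1^qx_2^q$. From now on, $D_u$ denotes $D(x_1,x_2)$. This subgroup centralizes $u$, and
$$D_u\text{ fixes }(u-1)V\text{ pointwise},\qquad u\,\Pi(D_u)\subseteq\Pi(H).\tag{3}$$
The inclusion holds because $x_1^qx_2^qy_1^qy_2^q=(x_1y_1)^q(x_2y_2)^q$ for $y_1,y_2\in D_u$.

**Lemma 5.4.** Let $A_1\subseteq A$ be internal of dimension $\alpha$. Let $R\subseteq A_1\times H$ be σ-internal, and suppose each fibre $R_u$ is a broad subset of $\Pi(D_u)$. Then there is $z\in H$ such that $\{k:(zk^{-1},k)\in R\}$ is broad.

*Proof.* By uniformity, $R$ contains an internal set of dimension greater than $\alpha$. By (3), its image under $(u,k)\mapsto uk$ has dimension at most $\alpha$. Apply pigeonhole. ∎

We now derive a contradiction, treating odd $p$ and $p=2$ separately.

## 6. The case of odd $p$

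Call $g$ *quadratic* on a module $W$ if $(g-1)^2W=0$. A *configuration* consists of:

- a subgroup $B$ of an internal section of $G$, and an almost faithful $B$-module $W$;
- a quadratic element $u\in B$, and an internal set $K\subseteq B$ of quadratic elements, such that $u^K$ is broad.

### A configuration exists

Apply Lemma 5.4 with $A_1=A$ and $R_u=D_u^{[q]}$, which is broad by Lemma 5.3. We obtain $z$ and a broad internal set $K$ such that each $k\in K$ satisfies $z=uk$ for some $u\in A$ with $k\in D_u$.

Put $B=C_H(z)\supseteq K$ and $W=\operatorname{Fix}_V(\langle z\rangle)$. This module is almost faithful by Lemma 4.1(e). For $w\in W$,
$$(k-1)w=(u^{-1}-1)w\in(u-1)V.$$
So $k$ is quadratic on $W$ by (3). Lemma 4.1(a) supplies an element of $K$ with a broad set of $K$-conjugates, and hence a configuration.

### A minimal configuration

Choose a configuration $(B,W,u,K)$ that minimizes $\max_{v\in K}|\langle u,v\rangle|$. Shrink $K$ so that $v\mapsto u^v$ is injective. Every broad internal subset of $K$ then also gives a configuration.

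Shrink $K$ again so that all pairs $(u,v)$ with $v\in K$ satisfy the same relations. There are only finitely many possibilities. Let $\Gamma=\langle u,v\rangle$ be the resulting abstract finite group, which is nonabelian. We regard each element of $\Gamma$ as a function of $v\in K$, and call it quadratic if all its values are quadratic.

If a nonconstant element has a set of values that is not broad, pass to a broad fibre of it. After finitely many such steps, every element of $\Gamma$ is either constant or has a broad set of values. We prove three claims.

**(i)** *Suppose $s,t\in\Gamma$ are quadratic, $s$ is constant, and $\langle s,t\rangle\ne\Gamma$. Then $s^t$ is constant.*

Otherwise $s$ and the values of $t$ would form a smaller configuration.

**(ii)** *If $s\in\Gamma'$ is constant and quadratic, then $s=1$.*

An element of $\Gamma'$ cannot generate $\Gamma$ together with $u$ alone or with $v$ alone. So repeated use of (i) shows that every conjugate of $s$ is constant. Its normal closure is therefore a fixed finite subgroup $N\le B$, normalized by $u$ and by all of $K$.

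By Lemma 4.1(e), the group $N_B(N)/N$, the module $\operatorname{Fix}_W(N)$ and the images of $u$ and $K$ form a configuration. Minimality forces $N=1$.

**(iii)** *Suppose $u=1+U$ and $t=1+T$ are quadratic on $W$, and $u^t$ commutes with $u$. Then $UTU=0$, and $[u,t]$ is quadratic.*

We have $U^t=(1-T)U(1+T)$. With $X=UTU$, this gives
$$UU^t=-X(1+T),\qquad U^tU=(1-T)X.$$
These are equal, so $2X=TX-XT$. The operator $X\mapsto TX-XT$ is nilpotent and $p$ is odd, so $X=0$. Hence $UU^t=U^tU=0$, and $[u,t]=1+U^t-U$ is quadratic.

### The contradiction

Put $t_0=v$ and $t_{i+1}=u^{t_i}$. Since $\Gamma$ is nilpotent, $t_i=u$ eventually. Let $t=t_i$ be the last term that does not commute with $u$.

Suppose $i\ge1$. Then $\langle u,t\rangle\le\langle u\rangle\Gamma'\ne\Gamma$. So $[u,t]$ is constant by (i), quadratic by (iii), and trivial by (ii). This contradicts the choice of $t$.

Hence $t=v$. Write $v=1+T$ on $W$. Then $UTU=0$ by (iii). The two operators
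$$U^{v^{\pm1}}=U\pm(UT-TU)-TUT$$
have product zero. So the element $k=u^v\big(u^{v^{-1}}\big)^{-1}$ of $\Gamma'$ acts as
$$k=1+2(UT-TU).$$
Using $U^2=T^2=UTU=0$, we see that $k$ is quadratic and stabilizes the flag
$$W\supseteq\ker U\supseteq UW\supseteq0.$$
This flag does not depend on $v$. By Lemma 4.1(e), the set of values of $k$ is not broad. So $k$ is constant, and $k=1$ by (ii).

Thus $v^2$ commutes with $u$. Since $p$ is odd, $\Gamma$ is abelian, a contradiction.

## 7. The case $p=2$

Call $(u,\tau,\rho)\in A\times H\times H$ *admissible* if $\tau=\sigma s$ for some $\sigma\in H$ and $s\in D_u$ such that
$$\rho\in D_u,\qquad\rho^2\in\Pi(D_u),\qquad\rho^s=\rho^{-1},\qquad\rho^\sigma=\rho,\qquad(\rho-1)(\sigma-1)V=0.\tag{4}$$
This is a σ-internal condition. Put
$$R(u,\tau)=\{\rho^2:(u,\tau,\rho)\text{ is admissible}\}.$$

**Lemma 7.1.** Let $u\in A$ and $\sigma\in\Pi(H)$. Let $F\subseteq D_u^{[q]}\cap C_H(\sigma)$ be broad. Then $R(u,(\sigma s)^e)$ is broad for some $s\in F$ and some $1\le e\le\ell$.

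*Proof.* The subgroup
$$E=\{y\in D_u\cap C_H(\sigma):(y-1)(\sigma-1)V=0\}$$
is normalized by every element of $F$. We first find $s\in F$ with a broad set of $E$-conjugates.

Let $\bar x$ consist of the pair chosen for $u$ together with a pair witnessing $\sigma\in\Pi(H)$. Then $D(\bar x)\le E$. Put $\Lambda=\langle\bar x\rangle$, and let $B$ be generated by the $\Lambda$-conjugates of $F$. By Lemmas 4.1(c) and 5.3(b), the group $B_1=B\cap D(\bar x)$ is broad.

Consider the elements $g\in H$ such that $g^K$ is not broad for any internal $K\subseteq B_1$. They form a subgroup. It is normalized by $\Lambda$, because $\Lambda$ centralizes $B_1$. If this subgroup contained $F$, it would contain $B$ and hence $B_1$, contrary to Lemma 4.1(d). So there are $s\in F$ and an internal $K\subseteq E$ with $s^K$ broad.

Let $e$ be the largest power of $2$ for which $(s^e)^K$ is broad, and put $r=s^e$. Then $e<\ell$. Shrink $K$ so that $t\mapsto r^t$ is injective, and then so that $(r^2)^t$ is constant. After a right translation, we have $K\subseteq C_E(r^2)$, and $L=r^K$ is still broad.

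By Lemma 4.1(a), some element $r^{t_1}\in L$ has a broad set of $L$-conjugates. Replacing $K$ by $Kt_1^{-1}$, we may assume that $r^L$ is broad.

For $g=r^t\in L$, put $\rho=r^{-1}g=[r,t]\in E$. Since $g^2=r^2$, we have $\rho^r=\rho^{-1}$. It follows that $r^g=r\rho^2$. So the elements $\rho^2=r^{-1}r^g$ form a broad subset of $\Pi(D_u)$.

Finally, $(\sigma s)^e=\sigma^er$, and (4) holds with $\sigma^e$ and $r$ in place of $\sigma$ and $s$. ∎

**Lemma 7.2.** There are $\tau\in H$ and an internal $A_1\subseteq A$ of dimension $\alpha$ such that $R(u,\tau)$ is broad for every $u\in A_1$.

*Proof.* Call $(u,v)\in A\times A$ *good* if $R(u,v^e)$ is broad for some $1\le e\le\ell$. By uniformity, this condition is σ-internal for each $e$.

We claim that every internal $Y\subseteq A\times A$ of dimension $2\alpha$ contains a good pair. For $(u,v)\in Y$, the set $(D_u\cap D_v)^{[q]}$ is broad by Lemma 5.3. So uniformity gives an internal set of dimension greater than $2\alpha$ consisting of triples $(u,v,s)$ with $(u,v)\in Y$ and $s\in(D_u\cap D_v)^{[q]}$.

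By (3), the map $(u,v,s)\mapsto(u,vs^{-1})$ takes values in $A\times\Pi(H)$. Its image therefore has dimension at most $2\alpha$, and it has a broad fibre over some $(u,\sigma)$. The elements $s$ in this fibre commute with $\sigma$. Lemma 7.1 now gives a good pair $(u,\sigma s)\in Y$, proving the claim.

It follows that some internal set of good pairs has dimension $2\alpha$. Otherwise, write the set of good pairs as an increasing union of internal sets. Each of them covers less than half of $A\times A$. Saturation, applied in the internal power set, then gives an internal $Y$ with $|Y|\ge|A|^2/2$ that avoids them all. This contradicts the claim.

By saturation and pigeonhole, we can fix $e$ while keeping dimension $2\alpha$. We can then fix $v$ so that the fibre $A_1$ has dimension $\alpha$. Take $\tau=v^e$. ∎

### The contradiction

Fix $\tau$ and $A_1$ from Lemma 7.2, and apply Lemma 5.4 with $R_u=R(u,\tau)$. Choosing witnesses internally, we obtain $z\in H$ and an internal set $F$ with two properties:

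- the set $\{\rho^2:\rho\in F\}$ is broad;
- for each $\rho\in F$, the triple $(u,\tau,\rho)$ is admissible, where $u=z\rho^{-2}$.

Let $j\ge1$ be maximal such that $\{\rho^{2^j}:\rho\in F\}$ is broad. For $\rho\in F$ write
$$t=\rho^{2^{j-1}},\qquad k=t^2.$$
Shrink $F$ so that $\rho\mapsto k$ is injective, and then so that $k^2=c$ is constant. The set of values of $k$ remains broad.

By (4), $\tau$ inverts each $\rho\in F$. Each $\rho$ commutes with $z$, and hence with every $z^{\tau^i}$. So the finite group
$$\Lambda=\langle c,\ z^{\tau^i}:i\in\mathbb Z\rangle$$
is centralized by $F$ and normalized by $\tau$. The module $W=\operatorname{Fix}_V(\Lambda)$ is almost faithful for $N_H(\Lambda)$. Put
$$W_1=W\cap\ker(\tau-1),\qquad W_2=W_1\cap(\tau-1)W.$$
These subspaces do not depend on $\rho$. Fix $\rho\in F$, with $u$, $\sigma$ and $s$ as in (4). We check that $k$ stabilizes the flag $W\supseteq W_1\supseteq W_2\supseteq0$.

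1. Let $w\in W$. Then $\rho^2w=u^{-1}w$, and $u$ commutes with $\rho$. So $(k-1)w\in(u-1)V$. By (3), both $s$ and $t$ fix this vector. By (4), so does $\sigma$. Hence $\tau=\sigma s$ fixes it, and $(k-1)W\subseteq W_1$.

2. Let $w\in W_1$. Since $\tau t^{-1}=t\tau$, step 1 gives
$$(\tau-1)t^{-1}w=(t-t^{-1})w=t^{-1}(k-1)w=(k-1)w.$$
So $(k-1)W_1\subseteq W_2$.

3. On $W$ we have $k^2=1$, so $k^\tau=k^{-1}=k$. Therefore $(k-1)(\tau-1)W=(\tau-1)(k-1)W=0$, and $(k-1)W_2=0$.

Thus a broad set stabilizes a flag in an almost faithful module. This contradicts Lemma 4.1(e).

Both cases are impossible. This proves Theorem 4, and with it Theorems 1 and 2. ∎

## References

1. J. Blasiak, T. Church, H. Cohn, J. Grochow, E. Naslund, W. Sawin, C. Umans, *On cap sets and the group-theoretic approach to matrix multiplication*, Discrete Analysis 2017:3.
2. J. Blasiak, T. Church, H. Cohn, J. Grochow, C. Umans, *Which groups are amenable to proving exponent two for matrix multiplication?*, arXiv:1712.02302.
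3. J. Blasiak, H. Cohn, J. Grochow, K. Pratt, C. Umans, *Matrix multiplication via matrix groups*, arXiv:2204.03826.
4. F. Behrend, *On sets of integers which contain no three terms in arithmetical progression*, Proc. Nat. Acad. Sci. USA 32 (1946).
5. H. Cohn, R. Kleinberg, B. Szegedy, C. Umans, *Group-theoretic algorithms for matrix multiplication*, FOCS 2005.
6. H. Cohn, C. Umans, *A group-theoretic approach to fast matrix multiplication*, FOCS 2003.
7. E. Croot, V. Lev, P. Pach, *Progression-free sets in $\mathbb Z_4^n$ are exponentially small*, Ann. of Math. 185 (2017).
8. S. Eberhard, L. Sabatini, *Probabilistic construction of some extremal $p$-groups*, arXiv:2502.05821.
9. J. Ellenberg, D. Gijswijt, *On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression*, Ann. of Math. 185 (2017).
10. E. Hrushovski, *On pseudo-finite dimensions*, Notre Dame J. Formal Logic 54 (2013).
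11. R. Kleinberg, W. Sawin, D. Speyer, *The growth rate of tri-colored sum-free sets*, arXiv:1607.00047.
12. S. Jennings, *The structure of the group ring of a $p$-group over a modular field*, Trans. Amer. Math. Soc. 50 (1941).
13. A. Lampert, *Slice rank and analytic rank for trilinear forms*, preprint (2024).
14. F. Petrov, *Combinatorial results implied by many zero divisors in a group ring*, preprint (2016).
15. L. Pyber, *How abelian is a finite group?*, in The Mathematics of Paul Erdős I, Springer, 1997.
16. I. Ruzsa, E. Szemerédi, *Triple systems with no six points carrying three triangles*, Colloq. Math. Soc. János Bolyai 18 (1978).
17. L. Sabatini, *Nilpotent subgroups of class 2 in finite groups*, arXiv:2107.13506.
18. W. Sawin, *Bounds for matchings in nonabelian groups*, arXiv:1702.00905.
19. J. Thompson, *A replacement theorem for $p$-groups and a conjecture*, J. Algebra 13 (1969).
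20. F. Wagner, *Dimensional groups and fields*, J. Symbolic Logic 85 (2020).
21. E. Zelmanov, *Solution of the restricted Burnside problem for groups of odd exponent*, Math. USSR-Izv. 36 (1991); *A solution of the restricted Burnside problem for 2-groups*, Math. USSR-Sb. 72 (1992).
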